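\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf1}
\newcommand{\mug}{\mu_\gamma}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\per}{\operatorname{Per}}
\title[Nearly maximal eigenfunctions in negative curvature]{Eigenfunctions of nearly maximal growth on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For every large $\lambda$ we construct a closed negatively curved surface, with uniformly bounded geometry and area at most $(\log\lambda)^C$, which has an $L^2$-normalized eigenfunction of frequency $\lambda$ and supremum at least $\lambda^{1/2}(\log\lambda)^{-C}$. Up to a power of $\log\lambda$, this eigenfunction saturates all the $L^q$ bounds of Sogge and all the geodesic restriction bounds of Burq, G\'erard and Tzvetkov. The same lower bounds hold for spectral windows of width $\lambda^{-A}$, with $A$ arbitrary, on a single complete negatively curved surface of bounded geometry. Thus the logarithmic gains known under nonpositive curvature and bounded geometry cannot be improved to power gains.
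\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a smooth complete surface with Gaussian curvature $K_g\le0$. Assume bounded geometry: the injectivity radius is positive, and $K_g$ and each of its covariant derivatives are bounded. Write $P=\sqrt{-\Delta_g}$, and let $R_\gamma$ be the restriction to a geodesic segment $\gamma$ of length one. For $2\le q\le\infty$, put
\[
 \mu(q)=\max\Big\{\frac14-\frac1{2q},\ \frac12-\frac2q\Big\},\qquad
 \mug(q)=\max\Big\{\frac14,\ \frac12-\frac1q\Big\}.
\]
The estimates of Sogge~\cite{Sogge} and of Burq, G\'erard and Tzvetkov~\cite{BGT} are
\begin{equation}\label{eq:unit}
 \|\1_{[\lambda,\lambda+1]}(P)\|_{2\to q}\lesssim\lambda^{\mu(q)},\qquad
 \|R_\gamma\1_{[\lambda,\lambda+1]}(P)\|_{2\to q}\lesssim\lambda^{\mug(q)}.
\end{equation}
They need no sign condition on the curvature, and their constants depend only on the bounds for the geometry~\cite{HSTZ,ZZhang}. Spherical harmonics saturate them.

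Nonpositive curvature gives a gain of a power of $\log\lambda$. On closed manifolds this goes back to B\'erard~\cite{Berard}. See~\cite{HT,HS,CZhang} for $L^q$ norms and~\cite{Chen,Blair} for restrictions. Huang, Sogge, Tao and Z.~Zhang~\cite{HSTZ}, and Z.~Zhang~\cite{ZZhang} for restrictions, showed that bounded geometry can replace compactness. In particular, for $(\log\lambda)^{-1}\le\eta\le1$,
\begin{equation}\label{eq:log}
\begin{aligned}
 \|\1_{[\lambda,\lambda+\eta]}(P)\|_{2\to q}&\lesssim\lambda^{\mu(q)}\eta^{1/2},&&q>6,\\
 \|R_\gamma\1_{[\lambda,\lambda+\eta]}(P)\|_{2\to q}&\lesssim\lambda^{\mug(q)}\eta^{1/2},&&q>4.
\end{aligned}
\end{equation}
The same two papers allow every $0<\eta\le1$ on negatively curved even asymptotically hyperbolic surfaces, with $\gamma$ nontrapped.

The bounds~\eqref{eq:log} are sharp for logarithmic windows, but this says nothing about thinner windows or about eigenfunctions. For these a power gain is expected. Sarnak~\cite{Sarnak} conjectured that $\|u\|_\infty\lesssim_\varepsilon\lambda^\varepsilon\|u\|_2$ for eigenfunctions on a closed negatively curved surface. Power gains are known for Hecke eigenfunctions~\cite{IS,Marshall} and after random perturbations of the Laplacian~\cite{IV}. In the other direction, arithmetic eigenfunctions can grow polynomially in dimension three~\cite{RS}, while the lower bounds obtained on closed arithmetic surfaces are of size $\lambda^{o(1)}$~\cite{IS,Milicevic}.

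Our first result shows that negative curvature and bounded geometry give no power gain, even when the surface is very small compared with the frequency.

\begin{theorem}\label{thm:closed}
There are constants $\lambda_0,C,C_1,C_2,\dots$ with the following property. For every $\lambda\ge\lambda_0$ there is a smooth closed connected surface $(M,g)$ with
\begin{equation}\label{eq:geometry}
 -1\le K_g\le-(\log\lambda)^{-C},\quad \inj(M)\ge1,\quad
 |\nabla^jK_g|\le C_j,\quad \Area(M)\le(\log\lambda)^C,
\end{equation}
and a real function $u$ with $-\Delta_gu=\lambda^2u$ and $\|u\|_{L^2(M)}=1$, such that
\begin{equation}\label{eq:lower}
 \|u\|_{L^q(M)}\ge\frac{\lambda^{\mu(q)}}{(\log\lambda)^C},\qquad
 \sup_\gamma\|u\|_{L^q(\gamma)}\ge\frac{\lambda^{\mug(q)}}{(\log\lambda)^C},
 \qquad 2\le q\le\infty.
\end{equation}
Moreover, for each $A$ and all $\lambda\ge\lambda_A$, the operator $P$ on this surface has at least $\lambda(\log\lambda)^{-C}$ eigenvalues, counted with multiplicity, in $[\lambda-\lambda^{-A},\lambda+\lambda^{-A}]$.
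\end{theorem}

In this class, therefore, B\'erard's bounds for the supremum and for the Weyl remainder are optimal apart from the power of the logarithm. We do not determine that power. The surface depends on $\lambda$, so Theorem~\ref{thm:closed} does not disprove Sarnak's conjecture for a fixed closed surface. It does show that the constant in any estimate $\|u\|_\infty\le C(M)\lambda^{1/2-\delta}\|u\|_2$ must exceed $\exp(\Area(M)^c)$ along our family, for an absolute $c>0$. The curvature is pinched only up to a power of $\log\lambda$, and we make no claim about constant curvature.

In the setting of~\cite{HSTZ,ZZhang}, one surface serves for all frequencies.

\begin{theorem}\label{thm:complete}
There are a constant $C$ and a smooth complete connected surface of bounded geometry, with $K_g<0$, on which the following holds. For each $A>0$, all $\lambda\ge\lambda_A$ and all $2\le q\le\infty$,
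\[
 \|\1_{[\lambda,\lambda+\lambda^{-A}]}(P)\|_{2\to q}\ge\frac{\lambda^{\mu(q)}}{(\log\lambda)^C},\qquad
 \sup_\gamma\|R_\gamma\1_{[\lambda,\lambda+\lambda^{-A}]}(P)\|_{2\to q}\ge\frac{\lambda^{\mug(q)}}{(\log\lambda)^C}.
\]
\end{theorem}

In particular, the estimates~\eqref{eq:log}, which are uniform in $\gamma$, already fail on this surface for $\eta=(\log\lambda)^{-2C-1}$.

The closest earlier results concern discrete models. Quantum cat maps~\cite{HB} can have logarithmically short periods, as found by Bonechi and De Bi\`evre~\cite{BDB}. Faure, Nonnenmacher and De Bi\`evre~\cite{FNDB} used these periods to construct scars, and Kim and Koirala~\cite{KK} used them to saturate the analogue of B\'erard's bound. Ganguly and Srivastava~\cite{GS} constructed localized eigenvectors on graphs of large girth.

Short periods come from the exact linearity of the cat map, and the main task is to reproduce this linearity in a Laplacian. We use a long tube whose ends are joined by a diverging lens. To leading order, a wave going once around is transformed by a quantum sawtooth map, which is a lift of a cat map (compare~\cite{LB}). There are three obstacles.

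First, the edge of the lens carries positive curvature. We find many states that avoid the edge for a full period, with superpolynomial accuracy. This was suggested by the very small fractal uncertainty exponents of Dyatlov and Jin~\cite{DJ}. The edge can then be replaced by negatively curved handles.

Second, the nonlinear terms, or aberrations, must be removed to precision $\lambda^{-\infty}$, although the small parameter is only a negative power of $\log\lambda$. Prescribing jets of a Poincar\'e map by changing the metric is an idea of Klingenberg and Takens~\cite{KT}. We need a quantum version whose order grows with $\lambda$. It combines Deprit's recursion~\cite{Deprit} with the ridge polynomials of Logan and Shepp~\cite{LS}.

Third, a quasimode need not be close to an eigenfunction (see~\cite{CdV}). We show that a sufficiently accurate one is close to an exact eigenfunction after a tiny conformal change.

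Section~\ref{sec:model} treats the sawtooth map, and Section~\ref{sec:lens} realizes it on a torus. Section~\ref{sec:exact} passes from quasimodes to eigenfunctions. Both theorems are proved in Section~\ref{sec:proofs}.

\subsection*{Notation}
We write $e(x)=e^{2\pi ix}$ and $D=-i\partial$, and identify $\T=\R/\Z$ with $[-\frac12,\frac12)$. The letters $c,C$ denote positive absolute constants that may change. The construction depends on a large integer $k$, which determines an integer $N$ with $\log N\asymp k\log k$. In the end $\lambda$ and $N$ differ by a factor at most $k^C$, so that $k\le\log\lambda\le k^2$. A quantity is \emph{negligible} if it is $O_A(N^{-A})$ for every $A$, uniformly in the other parameters. For example, $e^{-k^2}$ is negligible. We write $v\approx v'$ if $\|v-v'\|_2$ is negligible. A \emph{Gevrey bump} is a fixed smooth compactly supported function with $|\chi^{(m)}|\le C^{m+1}m!^2$.

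\section{A periodic quantum map on the circle}\label{sec:model}
Put $\nu=k^{-3}$ and $L_0=2k^{14}$. Define integers $U_j$, $j\in\Z$, by $U_0=0$, $U_1=1$ and $U_{j+1}=(L_0+2)U_j-U_{j-1}$. The matrix
\[
 \mathsf A=\begin{pmatrix}L_0+1&1\\L_0&1\end{pmatrix}
\]
satisfies $\mathsf A^j=U_j\mathsf A-U_{j-1}I$. Set
\[
 N=\operatorname{tr}\mathsf A^k=(L_0+2)U_k-2U_{k-1},\qquad h=(2\pi N)^{-1}.
\]
Then $N$ is even, $N\ge L_0U_k$ and $L_0^k\le N\le(L_0+2)^k$. By Cayley--Hamilton,
\begin{equation}\label{eq:CH}
 \mathsf A^{2k}=N\mathsf A^k-I,\qquad U_{j+2k}\equiv-U_j\pmod N.
\end{equation}
Let $\mathcal F_t=\exp(-it(hD_x)^2/(2h))$, and let $\mathcal K$ be multiplication by $e^{ix^2/(2h)}$. Both act on $L^2(\R)$. They also act on $L^2(\T)$, where the multiplier $\mathcal K$ has a corner at $x=\pm\frac12$. The sawtooth map is $\mathcal U=\mathcal F_{L_0}\mathcal K$ on $L^2(\T)$.

\begin{proposition}\label{prop:model}
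There are a number $\zeta$ with $|\zeta|=1$ and a subspace $\mathcal E\subset C^\infty(\T)$ of dimension at least $N/(16k)$ such that every unit vector $\psi\in\mathcal E$ satisfies
\[
 \mathcal U\psi\approx\zeta\psi,\qquad
 \1_{\{|x|>\frac12-\frac32\nu\}}\psi\approx0,\qquad
 \|(hD_x)^m\psi\|_2\le k(Ckm^2)^m\quad(m\ge1).
\]
\end{proposition}
Taking $m=k^2$ shows that the part of $\psi$ with frequencies $|hD_x|>k^6$ is negligible.

\subsection{The cat map on the fibers}
Write $x=y+\theta/N$, where $y\in N^{-1}\Z\cap[-\frac12,\frac12)$ and $0\le\theta<1$. This identifies $L^2(\T)$ unitarily with $L^2([0,1];\mathbb C^N)$. On $\mathbb C^N$, let $X$ be multiplication by $e(y)$ and let $T$ be the cyclic shift $T\phi(y)=\phi(y+1/N)$.

The operator $\mathcal F_{L_0}$ multiplies the $n$th Fourier coefficient by $e(-L_0n^2/(2N))$, which is $N$-periodic in $n$. It is therefore a function of $T$, and acts in the same way on every fiber. Hence $\mathcal U$ acts on the fiber over $\theta$ by
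\[
 \mathcal U_\theta=e\big(\tfrac{\theta^2}{2N}\big)\,\mathcal A\,e(\theta y),\qquad
 \mathcal A=\mathcal F_{L_0}\,e(Ny^2/2).
\]
For $(a,b)\in\Z^2$ put $\mathsf W(a,b)=e(ab/(2N))X^aT^b$. Since $TX=e(1/N)XT$ and $N$ is even,
\begin{align*}
 \mathsf W(a,b)\mathsf W(a',b')&=e\big(\tfrac{ba'-ab'}{2N}\big)\mathsf W(a+a',b+b'),\\
 \mathsf W(a+Na',b+Nb')&=(-1)^{ab'+a'b}\,\mathsf W(a,b).
\end{align*}
Direct calculation gives $e(-Ny^2/2)\,T\,e(Ny^2/2)=\mathsf W(1,1)$ and $\mathcal F_{L_0}^{-1}X\mathcal F_{L_0}=\mathsf W(1,L_0)$. Consequently $\mathcal A^{-1}\mathsf W(z)\mathcal A=\mathsf W(\mathsf Az)$ for $z\in\Z^2$.

By~\eqref{eq:CH}, conjugation by $\mathcal A^{2k}$ sends $X$ to $(-1)^{L_0U_k}X^{-1}=X^{-1}$ and $T$ to $\pm T^{-1}$. Thus $\mathcal A^{4k}$ commutes with $X$ and $T$, and equals a scalar $\zeta_0$.

Put $y_j=\mathcal A^{-j}y\mathcal A^j$ and $X_j=e(y_j)$. Then $X_jX_l=e(L_0U_{j-l}/N)X_lX_j$. Let $c_j\in[-\frac12,\frac12)$ be congruent to $U_j/N$ modulo one. By~\eqref{eq:CH}, $|c_j|\le U_k/N\le L_0^{-1}$ for all $j$. Also $c_0=c_{2k}=0$ and $c_1=1/N$. The number $b_j=c_{j+1}-2c_j+c_{j-1}$ is congruent to $L_0U_j/N$, and
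\begin{equation}\label{eq:b}
 |b_j|\le\frac4{L_0},\qquad
 \sum_{0\le l<j<2k}b_{j-l}=\sum_{j=0}^{2k-1}(c_{j+1}-c_j-c_1)=-\frac{2k}N.
\end{equation}
For every function $g$ on $\T$, we obtain
\begin{equation}\label{eq:shift}
 X_j^m\,g(y_l)=g(y_l+mb_{j-l})\,X_j^m,\qquad g(y_{j+2k})=g(-y_j).
\end{equation}

\subsection{States that avoid the corner}
Choose even cutoffs $\chi_0,\chi_1:\T\to[0,1]$ with $m$th derivatives bounded by $(C/\nu)^mm!^2$. Let $\chi_0$ equal one for $|y|\le\frac12-\nu$ and vanish near $\pm\frac12$. Let $\chi_1$ equal one for $|y|\le\frac12-4\nu$ and vanish for $|y|\ge\frac12-3\nu$. Call the following functions on $\T$ \emph{slow}:
\[
 \chi_1(y),\qquad g_\theta(y)=\chi_0(y)e(\theta y)\quad(|\theta|\le1),\qquad e(my)\quad(m\in\Z,\ |m|\le k^8).
\]
After $k^2$ integrations by parts, their Fourier coefficients with $|m|>k^8$ have negligible $\ell^1$ norm.

Let $Q=\chi_1(y_{2k-1})\cdots\chi_1(y_0)$. Telescoping gives $\|I-Q\|_{\rm HS}\le2k(9\nu N)^{1/2}$. Hence at most $144N/k$ singular values of $I-Q$ exceed $\frac12$. It follows that there is a subspace $\mathcal G\subset\mathbb C^N$ of dimension at least $N/2$ whose unit vectors have the form $Q\phi_0$ with $\|\phi_0\|\le2$.

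\begin{lemma}\label{lem:period}
For unit vectors $\phi\in\mathcal G$, $0\le\theta\le1$ and $0\le j\le4k$,
\[
 \1_{\{|y|>\frac12-2\nu\}}\,\mathcal U_\theta^j\phi\approx0,\qquad \mathcal U_\theta^{4k}\phi\approx\zeta_0\phi.
\]
\end{lemma}
\begin{proof}
Call a vector \emph{protected} if it is obtained from $\phi$ by applying at most $5k$ operators $g(y_l)$ with $g$ slow. We claim that every protected $\phi'$ satisfies
\begin{equation}\label{eq:protected}
 \1_{\{|y_j|>\frac12-2\nu\}}\phi'\approx0\qquad\text{for all }j.
\end{equation}
Indeed, $\phi'$ is a product of at most $7k$ slow factors applied to $\phi_0$. By~\eqref{eq:shift}, one of these factors is $\chi_1(y_j)$. Truncate the Fourier series of each factor to its left at $|m|\le k^8$, with negligible error. Commuting $\chi_1(y_j)$ through any of the resulting monomials translates $\chi_1$ by at most $28k^9/L_0<\nu$. Every term is therefore annihilated by the projection in~\eqref{eq:protected}.

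Thus two bounded functions of $y_j$ that agree on $|y|\le\frac12-2\nu$ have the same effect on protected vectors, up to negligible errors. With $g=g_\theta$, this gives
\begin{equation}\label{eq:power}
\begin{aligned}
 \mathcal U_\theta^j\phi&=e\big(\tfrac{j\theta^2}{2N}\big)\mathcal A^je(\theta y_{j-1})\cdots e(\theta y_0)\phi\\
 &\approx e\big(\tfrac{j\theta^2}{2N}\big)\mathcal A^jg(y_{j-1})\cdots g(y_0)\phi.
\end{aligned}
\end{equation}
The first assertion now follows from~\eqref{eq:protected}.

Next, $g(y+a)=e(\theta a)g(y)$ when $|y|\le\frac12-2\nu$ and $|a|\le\nu$. Let $b=b_{j-l}$, and let $\phi'$ be protected with at most $4k$ factors. By~\eqref{eq:shift},
\begin{align*}
 g(y_j)g(y_l)\phi'
 &\approx\sum_{|m|\le k^8}\widehat g(m)\,g(y_l+mb)X_j^m\phi'
 \approx g(y_l)\sum_{|m|\le k^8}\widehat g(m)e(m\theta b)X_j^m\phi'\\
 &\approx g(y_l)g(y_j+\theta b)\phi'
 \approx e(\theta^2b)\,g(y_l)g(y_j)\phi'.
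\end{align*}
Take $j=4k$ in~\eqref{eq:power}, and use this rule $O(k^2)$ times to reverse the order of the rightmost $2k$ factors. By~\eqref{eq:b}, this produces the scalar $e(-2k\theta^2/N)$, which cancels the prefactor. Since $g(y_{j+2k})=\bar g(y_j)$, we get
\[
 \mathcal U_\theta^{4k}\phi\approx\zeta_0\,\bar g(y_{2k-1})\cdots\bar g(y_0)\,g(y_0)\cdots g(y_{2k-1})\phi.
\]
The factors cancel in pairs from the middle, by~\eqref{eq:protected}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:model}}
Fix a Gevrey bump $a\in C_c^\infty((0,1))$ with $\|a\|_2=1$. On the space $\{a(\theta)\phi:\phi\in\mathcal G\}$, consider the contractions
\[
 \Pi_\zeta=\frac1{4k}\sum_{j=0}^{4k-1}\zeta^{-j}\mathcal U^j,\qquad \zeta^{4k}=\zeta_0.
\]
Parseval's identity gives $\sum_\zeta\Pi_\zeta^*\Pi_\zeta=I$. For some $\zeta$, therefore, $\|\Pi_\zeta\|_{\rm HS}^2\ge\dim\mathcal G/(4k)$. This operator has at least $\dim\mathcal G/(8k)$ singular values that are at least $(8k)^{-1/2}$. Let $\mathcal E$ be the span of the corresponding left singular vectors.

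Each unit vector of $\mathcal E$ is $\Pi_\zeta(a\phi)$ with $\|\phi\|\le(8k)^{1/2}$. The first two assertions follow from Lemma~\ref{lem:period}. For the last one, note that $hD_x=(2\pi)^{-1}D_\theta$. If $j\le4k$, then $\mathcal U_\theta^j$ is holomorphic in $\theta$ and bounded by $C$ within distance $1/k$ of $[0,1]$. Apply Cauchy's estimates and the Leibniz rule.\qed

\section{Realization by a Laplacian}\label{sec:lens}
We seek a metric of the form
\begin{equation}\label{eq:metric}
 g_0=f^2dt^2+w^2dx^2,\qquad f=1+\sigma V(s,x),\qquad w=1+\sigma w_1(s),
\end{equation}
where $|x|\le\frac12$, $s=\epsilon t\in\R/L\Z$ and $\sigma=\epsilon^2$. The parameter $\epsilon$ will lie between two negative powers of $k$. Put
\[
 \omega=(\epsilon h)^{-1},\qquad\xi=hD_x,\qquad\tau=hD_s.
\]
Then
\begin{equation}\label{eq:Helmholtz}
 \omega^{-2}fw\,e^{-i\omega t}(\Delta_{g_0}+\omega^2)e^{i\omega t}
 =fw-\sigma\,\xi\frac fw\xi-(1+\sigma\tau)\frac wf(1+\sigma\tau).
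\end{equation}
The leading term is $-2\sigma(\tau+\frac12\xi^2-V)$. We take $V=\sum_{j=0}^d\sigma^jV_j$ with $d=k^2$. The term $V_0$ will produce the sawtooth map, and the other terms will cancel the aberrations.

\subsection{The linear lens}
Put $\ell=k^{-10}$ and $I_0=[\ell/3,2\ell/3]$. Choose nonnegative Gevrey bumps $\vartheta_0,\vartheta_1$ of integral one. Let $\vartheta_0$ be supported in $[\frac14,\frac34]$ and positive on $[\frac13,\frac23]$, and let $\vartheta_1$ be supported in $[\frac13,\frac23]$. For $\frac12\le\kappa_0\le2$, set
\[
 \kappa(s)=\kappa_0\ell^{-1}\vartheta_0(s/\ell),\qquad V_0=\tfrac12\kappa(s)x^2,\qquad H_0=\tfrac12\xi^2-V_0.
\]
The Hamilton flow of $H_0$ from time $0$ to time $s$ is
\[
 \Phi_s=\begin{pmatrix}J_1&J_2\\J_1'&J_2'\end{pmatrix},\qquad J_1''=\kappa J_1,\quad J_2''=\kappa J_2.
\]
On $[0,\ell]$ we have $J_1,J_2'=1+O(\ell)$, $J_2=O(\ell)$ and $J_1'=O(1)$. Moreover $J_1'(\ell)=\kappa_0+O(\ell)$. Fix $\kappa_0$ so that $J_1'(\ell)=1$, and put
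\[
 a_0=J_2'(\ell)-1,\qquad a_1=J_1(\ell)-1,\qquad L=L_0+\ell-a_0-a_1.
\]
Since $\det\Phi_\ell=1$, we have $\Phi_\ell=\big(\begin{smallmatrix}1&a_1\\0&1\end{smallmatrix}\big)\big(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\big)\big(\begin{smallmatrix}1&a_0\\0&1\end{smallmatrix}\big)$.

Let $\mathcal M_s$ be the propagator of $\tau+H_0$ on $L^2(\R)$. A metaplectic operator is determined by its matrix up to a unimodular constant~\cite[Theorem~11.9]{Zworski}. Hence
\begin{equation}\label{eq:monodromy}
 \mathcal M_L=\zeta_1\,\mathcal F_{-a_0}\mathcal F_{L_0}\mathcal K\mathcal F_{a_0},\qquad|\zeta_1|=1.
\end{equation}
For a symbol $a(s,z)$, $z=(x,\xi)$, write $a^\sharp(s,z)=a(s,\Phi_sz)$. Then $\mathcal M_s^{-1}\Op(a)\mathcal M_s=\Op(a^\sharp)$, where $\Op$ is the $h$-Weyl quantization.

Let $w_1$ be the $L$-periodic function with $w_1(0)=0$ and
\[
 w_1''=1-L\ell^{-1}\vartheta_1(s/\ell)\quad\text{on }[0,L].
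\]
Its only purpose is to make the curvature strictly negative.

Call a function of $s$ \emph{tame} if its derivatives of order $m\le3d$ are bounded by $k^{C(m+1)}$. The functions $\kappa$ and $w_1$ are tame, and so are $J_1,J_2$, by differentiating their equations. The combinatorial factors in the Leibniz and chain rules are at most $m^{Cm}\le k^{Cm}$. Tameness therefore survives any fixed number of products and compositions.

The next lemma says that polynomials in $x$ alone, placed along the lens, produce an arbitrary polynomial in $(x,\xi)$. To keep the bound polynomial in the degree, we measure polynomials on a very elongated ellipse. Put $r_0=(J_2/J_1)(\ell/2)$, introduce coordinates $y=(y_1,y_2)$ by
\[
 x+r_0\xi=k^8y_1,\qquad\xi=k^{21}y_2,
\]
and let $\mathcal D=\{|y|\le1\}$. This ellipse contains the square $|x|,|\xi|\le k^7$. Kellogg's inequality~\cite{Kellogg} states that $\sup|\nabla_yp|\le(\deg p)^2\sup|p|$ on the unit disk, for real polynomials $p$. Thus
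\begin{equation}\label{eq:Markov}
 \sup_{\mathcal D}|\nabla_zp|\le\sup_{\mathcal D}|p|\qquad\text{if }\deg p\le Cd.
\end{equation}

\begin{lemma}\label{lem:ridge}
Let $p(x,\xi)$ be a real polynomial of degree at most $n=2d+2$. There is a real polynomial $\mathcal Tp(s,x)$ in $x$, of degree at most $\deg p$ and with smooth coefficients supported in $I_0$, such that
\[
 \int(\mathcal Tp)^\sharp\,ds=p,\qquad
 \sup_{I_0\times\mathcal D}|\partial_s^m(\mathcal Tp)^\sharp|\le k^{C(m+1)}\sup_{\mathcal D}|p|\quad(m\le3d).
\]
\end{lemma}
\begin{proof}
Let $\mathbf e_\theta=(\cos\theta,\sin\theta)$, and let $\mathsf U_m$ be the Chebyshev polynomial defined by $\mathsf U_m(\cos\theta)=\sum_{l=0}^me^{i(m-2l)\theta}$. We use the identity~\cite{LS}
\[
 \int_{|y|\le1}\mathsf U_m(\mathbf e_\theta\cdot y)\mathsf U_{m'}(\mathbf e_{\theta'}\cdot y)\,dy
 =\frac{\pi\delta_{mm'}}{m+1}\mathsf U_m(\cos(\theta-\theta')).
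\]
Define
\[
 \mathcal Rp(\theta,r)=\sum_{m=0}^n\frac{m+1}\pi\,\mathsf U_m(r)\int_{|y|\le1}p\,\mathsf U_m(\mathbf e_\theta\cdot y)\,dy.
\]
Its degree in $r$ is at most $\deg p$. The function $\theta\mapsto\mathcal Rp(\theta,\mathbf e_\theta\cdot y)$ is a trigonometric polynomial of degree at most $n$ in $2\theta$, with mean value $p(y)$. These statements follow from the identity when $p=\mathsf U_m(\mathbf e_{\theta'}\cdot y)$. Such functions with $m\le\deg p$ span all polynomials of degree at most $\deg p$, so they hold in general. For $|y|\le1$, the trigonometric polynomial is bounded by $Cn^4\sup_{\mathcal D}|p|$.

By rescaling a Gevrey bump, choose a tame function $\varrho$ of period $\pi/(n+1)$ with $\int_{-\pi/2}^{\pi/2}\varrho=1$, vanishing within $1/(n+1)$ of $\pm\pi/2$. It is orthogonal to $e^{2il\theta}$ for $0<|l|\le n$. Hence
\[
 p=\int_{-\pi/2}^{\pi/2}\varrho(\theta)\,\mathcal Rp(\theta,\mathbf e_\theta\cdot y)\,d\theta.
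\]
For $s\in I_0$ we have $x^\sharp=J_1x+J_2\xi=R(s)\,\mathbf e_{\theta(s)}\cdot y$, where
\[
 \tan\theta(s)=k^{13}(J_2/J_1-r_0),\qquad R(s)=k^8J_1/\cos\theta(s).
\]
Since $(J_2/J_1)'=J_1^{-2}$, the tame function $\theta(s)$ is increasing, and $\tan\theta(s)$ covers $[-k^3/7,k^3/7]$. On the support of $\varrho$ we have $|\tan\theta|\le n+1<k^3/7$. We may therefore take
\[
 \mathcal Tp(s,x)=\varrho(\theta(s))\,\theta'(s)\,\mathcal Rp\big(\theta(s),x/R(s)\big).
\]
The derivative bounds follow from Bernstein's inequality in $\theta$ and the chain rule.
\end{proof}

\subsection{Cancellation of the aberrations}
In this subsection we use formal power series $a=\sum\sigma^ja_j$. The coefficients are polynomials in $(x,\xi)$ that depend smoothly on $s\in[0,L]$, and we identify them with their Weyl quantizations. Products are compositions of operators, and $a^*=a$ means that the symbol is real. The number $h$ is fixed.

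Given a real series $V$ with leading term $V_0$, define real series $\alpha,\beta$ by
\begin{equation}\label{eq:alpha}
 1+\sigma(\alpha-\beta)=\frac fw,\qquad 1+\sigma(\alpha+\beta)=fw-\sigma\,\xi\frac fw\xi.
\end{equation}
Then $\alpha_0=-H_0$, and for $j\ge1$,
\begin{equation}\label{eq:alphaj}
\begin{aligned}
 (\alpha-\beta)_j&=V_j-w_1(\alpha-\beta)_{j-1},\\
 (\alpha+\beta)_j&=V_j+w_1V_{j-1}-\xi(\alpha-\beta)_{j-1}\xi.
\end{aligned}
\end{equation}
Define $E,B,Z,H$ recursively by
\begin{gather}
 B=\alpha+\beta E,\qquad 2E+\sigma\big([\tau,E]+EB+\beta+\alpha E\big)=0,\label{eq:E}\\
 Z=(1-E^*E)^{-1/2},\qquad ZH=[\tau,Z]-BZ.\label{eq:Z}
\end{gather}
Thus $E_0=0$, $Z_0=1$, and the leading coefficient of $H$ is $H_0$.

These series reduce~\eqref{eq:Helmholtz} to an equation of first order. Suppose that $(\tau+H)\psi=0$, and put $a=Z\psi$ and $b=Ea$. Then $\tau a=\alpha a+\beta b$ and $\sigma\tau b=-2b-\sigma(\beta a+\alpha b)$. Hence $\phi_\pm=(1\pm E)Z\psi$ satisfy
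\begin{equation}\label{eq:system}
 (1+\sigma\tau)\phi_+=\frac fw\phi_-,\qquad(1+\sigma\tau)\phi_-=\Big(fw-\sigma\,\xi\frac fw\xi\Big)\phi_+.
\end{equation}
In particular, the operator~\eqref{eq:Helmholtz} annihilates $\phi_+$.

The series $H$ is real. To see this, put $\Gamma=1-E^*E$. Equation~\eqref{eq:E} and its adjoint give $[\tau,\Gamma]=B^*\Gamma-\Gamma B$. Since $Z^*=Z$ and $Z^{-1}=Z\Gamma=\Gamma Z$,
\[
 H-H^*=Z\Gamma[\tau,Z]+[\tau,Z]\Gamma Z+Z(B^*\Gamma-\Gamma B)Z=[\tau,Z\Gamma Z]=0.
\]
Finally, define a real series $G=\sum_{j\ge1}\sigma^jG_j$ by
\begin{equation}\label{eq:G}
 \sigma\partial_\sigma H=\partial_sG+\frac ih[H,G],\qquad G|_{s=0}=0.
\end{equation}
The value $G|_{s=L}$ measures how the propagator over one period depends on $\sigma$.

\begin{proposition}\label{prop:formal}
There are real polynomials $V_j(s,x)$, $1\le j\le d$, supported in $s\in I_0$, for which $G_j|_{s=L}=0$ for all $j\le d$. If $a$ is any of $V,\alpha,\beta,E,B,Z,H,G$, then
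\begin{equation}\label{eq:coeff}
 \deg a_j\le2j+2,\qquad\sup_{[0,L]\times\mathcal D}|\partial_s^ma_j^\sharp|\le k^{C(m+j+1)},\qquad0\le j,m\le d.
\end{equation}
\end{proposition}
\begin{proof}
By~\eqref{eq:alphaj}--\eqref{eq:Z}, each of
\begin{equation}\label{eq:list}
 \alpha_j-V_j,\quad\beta_j,\quad E_j,\quad B_j-V_j,\quad Z_j,\quad H_j+V_j
\end{equation}
is determined by $V_0,\dots,V_{j-1}$. Since $H_0$ is quadratic, $(\partial_sa+\frac ih[H_0,a])^\sharp=\partial_sa^\sharp$. The coefficient of $\sigma^j$ in~\eqref{eq:G} is therefore
\[
 \partial_sG_j^\sharp=R_j^\sharp-jV_j^\sharp,\qquad R_j=j(H_j+V_j)-\sum_{0<l<j}\frac ih[H_l,G_{j-l}].
\]
The real symbol $R_j$ is also determined by $V_0,\dots,V_{j-1}$. We set
\[
 V_j=\frac1j\,\mathcal T\Big(\int_0^LR_j^\sharp\,ds\Big).
\]
Lemma~\ref{lem:ridge} then gives $G_j|_{s=L}=0$.

For the degrees, observe that the series with $\deg a_j\le2j$ form an algebra. If it contains $\sigma V$, then it contains $\sigma\alpha,\sigma\beta,E,\sigma B,Z$ and $\sigma H$. A commutator lowers the total degree by two. By induction, $R_j$, $V_j$ and $G_j$ have degree at most $2j+2$. In particular, Lemma~\ref{lem:ridge} is applicable at every step.

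For the sizes, let $\Lambda_0$ be a sufficiently large fixed power of $k$, and put
\[
 \|a\|_m=\sum_{l=0}^m\frac1{l!\,\Lambda_0^l}\sup_{[0,L]\times\mathcal D}|\partial_s^la^\sharp|,\qquad m\le3d.
\]
The symbols $\xi,w_1$ and all coefficients of order zero have norm at most $k^C$. Weyl composition commutes with $a\mapsto a^\sharp$, and for polynomials it is given by the finite Moyal series. By~\eqref{eq:Markov}, in degrees at most $Cd$,
\[
 \|ab\|_m+h^{-1}\|[a,b]\|_m\le C\|a\|_m\|b\|_m.
\]
Since $[\tau,a]^\sharp=-ih\partial_sa^\sharp-[H_0,a]^\sharp$, we also have $\|[\tau,a]\|_{m-1}\le k^C\|a\|_m$. Integration of $a^\sharp$ in $s$ and the operator $\mathcal T$ each cost at most $k^C$.

We claim that $\|a_j\|_{3d-2j}\le\Lambda^{2j-1}$ for $1\le j\le d$, where $\Lambda$ is a large fixed power of $k$. Assume this below order $j$. Consider a product of at most four coefficients, each of order less than $j$, with total order at most $j$. Either its total order is less than $j$, or at least two factors have positive order. In both cases its norm is at most $k^C\Lambda^{2j-2}$, with $C$ independent of $\Lambda$. The same bound holds for the commutators in $R_j$.

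The equations of order $j$ contain $O(d^4)$ such terms, if we compute $Z$ from $Z^2(1-E^*E)=1$. From their sums we obtain the symbols~\eqref{eq:list}, and then $R_j,V_j,G_j$, by a bounded number of operations of cost $k^C$. At most two $s$-derivatives are used. All coefficients of order $j$ thus have norm at most $k^C\Lambda^{2j-2}$. Choosing $\Lambda\ge k^C$ closes the induction and proves~\eqref{eq:coeff}.
\end{proof}

\subsection{Quasimodes on the torus}
From now on, every series is truncated at order $d$ and $\sigma=\epsilon^2$ is a number. Fix a sufficiently large absolute constant $C_*$, and assume
\begin{equation}\label{eq:epsilon}
 k^{-C_*-16}\le\epsilon\le k^{-C_*},\qquad \zeta\zeta_1\,e^{i\omega^2hL}=1.
\end{equation}
Note that $\omega^2hL=\omega L/\epsilon$. Let $\T^2$ be the torus with coordinates $t\in\R/(L/\epsilon)\Z$ and $x\in\T$. The metric~\eqref{eq:metric} is smooth off the segment
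\[
 S=\{x=\pm\tfrac12,\ \ell/4\le s\le3\ell/4\}.
\]
Let $g_{\rm e}=dt^2+dx^2$. On $\T^2\setminus S$ we have
\begin{equation}\label{eq:g0}
 |\partial_{t,x}^m(g_0-g_{\rm e})|\le C_m\sigma k^C,\qquad K_{g_0}\le-\tfrac12\sigma^2.
\end{equation}
The first bound follows from~\eqref{eq:Markov}, \eqref{eq:coeff} and $\partial_t=\epsilon\partial_s$. For fixed $m$, the finitely many $k$ with $d<m$ affect only $C_m$. For the second bound, compute
\[
 K_{g_0}=-\frac{\sigma V_{xx}}{fw^2}-\frac{\sigma^2w_1''}{f^2w}+\frac{\sigma^3w_1'V_s}{f^3w}.
\]
If $s\in I_0$, then $V_{xx}=\kappa+O(\sigma k^C)\ge1$, and the first term dominates. If $s\notin I_0$, then $V_{xx}=\kappa\ge0$ and $w_1''=1$, while the last term is $O(\sigma^3k^C)$.

\begin{proposition}\label{prop:torus}
There is a linear map $\psi\mapsto v_\psi$ from $\mathcal E$ to $H^2(\T^2)$ with the following properties. For unit $\psi$, the function $v=v_\psi$ vanishes within distance $\nu/4$ of $S$, and
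\[
 (\Delta_{g_0}+\omega^2)v\approx0,\qquad\|v(t,\cdot)\|_{L^2(\T)}=1+O(k^{-10})\quad\text{for all }t.
\]
At $t_0=L/(2\epsilon)$, the part of $v$ with frequencies $|hD_x|>3k^6$ is negligible, and $\|\partial_tv-i\omega v\|_{L^2(\T)}\le k^{-10}\omega$.
\end{proposition}
\begin{proof}
Extend $\chi_0\psi$ by zero from $[-\frac12,\frac12]$ to $\R$, and put $\Psi_0=\mathcal F_{-a_0}(\chi_0\psi)$. Let $\chi(z)$ be a fixed cutoff dilated by $k^7$, supported where $|x|,|\xi|\le k^7$ and equal to one where $|x|,|\xi|\le k^7/2$. Write $\widetilde a=\mathcal M_s\Op(\chi a^\sharp)\mathcal M_s^{-1}$. For the moment let $\sigma$ vary in $[0,k^{-2C_*}]$, and solve
\[
 (\tau+\mathcal H)\Psi=0,\qquad\Psi(0)=\Psi_0,\qquad\mathcal H=H_0+\widetilde{H-H_0}.
\]
This evolution is unitary. All functions below have Schwartz seminorms bounded by powers of $N$. By interpolation, a negligible $L^2$ error is negligible in every Schwartz seminorm.

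\emph{Localization.} The function $\mathcal M_s^{-1}\Psi(s)$ evolves under the real symbol $\chi(H-H_0)^\sharp$. The $z$-derivatives of order $m$ of this symbol are at most $C_m\sigma k^C$. Its flow moves points by $o(\nu)$ during $[0,L]$.

Dilate phase space by $\nu^{-1}$, which replaces $h$ by $h\nu^{-2}$, and rescale $[0,L]$ to $[0,1]$. The Hamiltonian then lies in a bounded subset of the symbol class $S(1)$, as do cutoffs that vary on the scale $\nu$. Egorov's theorem~\cite[Theorem~11.1]{Zworski}, whose proof is uniform on such subsets, transports microlocal supports by the flow with negligible errors. By Proposition~\ref{prop:model} and $\ell k^6=o(\nu)$, the function $\mathcal M_s^{-1}\Psi(s)$ is microlocally negligible outside
\[
 \{|x|\le\tfrac12-\nu,\ |\xi|\le2k^6\}.
\]
Hence $\Psi(s)$ is negligible at frequencies $|\xi|>3k^6$. If $s\le\ell$, it is also negligible on $|x|\ge\frac12-\frac12\nu$.

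On functions localized in this way, the cutoff $\chi$ has negligible effect in the Weyl calculus. Thus $\widetilde a\,\widetilde b$ acts as $\widetilde{ab}$, and $[\tau,\widetilde a]$ acts as $\widetilde{[\tau,a]}$. By~\eqref{eq:coeff}, truncation at order $d=k^2$ changes the formal identities by $O_m(k^{C_m}(\sigma k^C)^d)$ in $C^m([0,L]\times\mathcal D)$. This is negligible, also after division by $\sigma$. We may therefore apply those identities to $\Psi$, with negligible errors.

\emph{The return map.} Put $r=(ih\partial_\sigma-\sigma^{-1}\widetilde G)\Psi$. By~\eqref{eq:G},
\[
 (\tau+\mathcal H)r=-ih\Big(\partial_\sigma\mathcal H-\sigma^{-1}\big(\partial_s\widetilde G+\tfrac ih[\mathcal H,\widetilde G]\big)\Big)\Psi\approx0.
\]
Since $r(0)=0$, Duhamel's formula gives $r(L)\approx0$. Since $G|_{s=L}=0$, we obtain $\partial_\sigma\Psi(L)\approx0$. Integration from $\sigma=0$ yields $\Psi(L)\approx\mathcal M_L\Psi_0$.

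Let $\per\phi=\sum_{n\in\Z}\phi(\cdot+n)$. Periodization commutes with Fourier multipliers. By~\eqref{eq:monodromy} and Proposition~\ref{prop:model},
\begin{equation}\label{eq:return}
 \per\Psi(L)\approx\zeta_1\mathcal F_{-a_0}\mathcal U(\chi_0\psi)\approx\zeta\zeta_1\per\Psi(0).
\end{equation}

\emph{The quasimode.} Fix $\sigma$ again as in~\eqref{eq:epsilon}. Put
\[
 \phi_\pm=(1\pm\widetilde E)\widetilde Z\Psi,\qquad v(t,\cdot)=e^{i\omega t}\per\phi_+(\epsilon t).
\]
For $s\le\ell$, we have $\per\phi_\pm\approx\phi_\pm$ on $|x|\le\frac12$, and both sides are negligible within $\nu/2$ of $x=\pm\frac12$. For $s\notin[\ell/4,3\ell/4]$, the metric is invariant under translation in $x$. In both regions, \eqref{eq:system} and~\eqref{eq:Helmholtz} give $(\Delta_{g_0}+\omega^2)v\approx0$.

In the second region, the symbols $E,Z,H$ are independent of $x$ and are determined by the jet of $w_1$ at $s$. They act on $\Psi$ as Fourier multipliers, up to negligible errors, and they agree at $s=0$ and $s=L$. By~\eqref{eq:return} and~\eqref{eq:epsilon}, the Cauchy data of $v$ at $t=0$ and $t=L/\epsilon$ differ negligibly. A negligible correction, linear in $\psi$, makes them equal. Multiplication by a cutoff near $S$ also changes $v$ negligibly.

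It remains to check the norms. We have $\|\per\Psi(s)\|_2\approx1$. For $s\le\ell$ this follows from unitarity and localization. For $s\ge\ell$ it follows because $H$ is a real Fourier multiplier. In both ranges, $\per\phi_\pm=\per\Psi+O_{L^2}(\sigma k^C)$. Finally, \eqref{eq:system} gives $\partial_tv\approx i\omega w^{-1}e^{i\omega t}\per\phi_-$ at $t_0$. The remaining assertions follow.
\end{proof}

\subsection{Concentration at a point and along a geodesic}
We now use the large dimension of $\mathcal E$. For the supremum, this is the trace argument of~\cite{KK}.

\begin{lemma}\label{lem:large}
There is a real $v\in H^2(\T^2)$ with $\|v\|_2=1$, vanishing within distance $\nu/4$ of $S$, such that $(\Delta_{g_0}+\omega^2)v\approx0$ and
\begin{equation}\label{eq:large}
\begin{gathered}
 \|v\|_\infty\ge k^{-C}\omega^{1/2},\qquad\|v\|_{L^1(\gamma)}\ge k^{-C}\omega^{1/4},\\
 \|v\|_q\ge k^{-C}\omega^{\mu(q)}\quad(2\le q\le6).
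\end{gathered}
\end{equation}
Here $\gamma$ is a geodesic segment of length at most $2$ in $\{t_0\le t\le t_0+1\}$.
\end{lemma}
\begin{proof}
Let $v_j$ be the images of an orthonormal basis of $\mathcal E$. Then $\int_\T\sum_j|v_j(t_0,x)|^2dx\ge cN/k$. For some $x_1$, therefore, the functional $\psi\mapsto v_\psi(t_0,x_1)$ has norm at least $c(N/k)^{1/2}\ge k^{-C}\omega^{1/2}$.

Write $\widehat v(t,n)$ for the Fourier coefficients in $x$. Divide the range $|n|\le3k^6N$ into intervals whose length is a small constant times $\omega^{1/2}$. One such interval $I$ satisfies
\begin{equation}\label{eq:block}
 \sum_j\sum_{n\in I}|\widehat v_j(t_0,n)|^2\ge ck^{-7}|I|.
\end{equation}
For $n\in I$ and $t_0\le t\le t_0+1$, put
\[
 \varpi_n=\big(\omega^2-(2\pi n/w)^2\big)^{1/2},\qquad\Theta_n(t)=\int_{t_0}^t\varpi_n\,dt'.
\]
Then $\varpi_n=\omega(1+O(k^{-10}))$. If $\psi$ is a unit vector, $Y=\widehat v_\psi(\cdot,n)$ satisfies $w^{-1}(wY')'+\varpi_n^2Y\approx0$. Since $\partial_tw=O(k^{-10})$, the functions $Y_\pm=\frac12(Y\pm Y'/(i\varpi_n))$ obey
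\[
 Y_\pm'=\pm i\varpi_nY_\pm+O(k^{-10})(|Y_+|+|Y_-|)
\]
up to negligible errors. Also $Y_-(t_0)=O(k^{-10})$. Gronwall's inequality gives
\begin{equation}\label{eq:WKB}
 \widehat v_\psi(t,n)=e^{i\Theta_n(t)}\widehat v_\psi(t_0,n)+O(k^{-10})\|\psi\|_2.
\end{equation}

Fix $n_0\in I$ and put $X(t)=-(2\pi)^{-1}\partial_n\Theta_n(t)|_{n=n_0}$. Then $X'=2\pi n_0/(w^2\varpi_{n_0})$. By Clairaut's relation, each curve $x=x_0+X(t)$ is a geodesic. Consider
\[
 \mathcal L_{x_0}v=\int_{t_0}^{t_0+1}v(t,x_0+X(t))\,e^{-i\Theta_{n_0}(t)}e(-n_0X(t))\,dt.
\]
Since $|\partial_n^2\Theta_n|\le C/\omega$, we have $|\Theta_n-\Theta_{n_0}+2\pi(n-n_0)X|\le1$ for $n\in I$. By~\eqref{eq:WKB}, the $n$th Fourier coefficient of $x_0\mapsto\mathcal L_{x_0}v_\psi$ is $m_n\widehat v_\psi(t_0,n)$, with $|m_n|\ge\frac12$, plus a linear functional of $\psi$ of norm $O(k^{-10})$.

Let $\Pi_I$ be the projection onto the Fourier modes in $I$. By Parseval's identity and~\eqref{eq:block},
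\[
 \int_\T\sum_j|\mathcal L_{x_0}v_j|^2dx_0\ge\int_\T\sum_j|\mathcal L_{x_0}\Pi_Iv_j|^2dx_0\ge ck^{-7}\omega^{1/2}.
\]
Thus, for suitable $x_2,x_3$, the functionals $\psi\mapsto\mathcal L_{x_2}v_\psi$ and $\psi\mapsto\mathcal L_{x_3}\Pi_Iv_\psi$ have norm at least $k^{-4}\omega^{1/4}$. Let $\gamma$ be the curve $x=x_2+X(t)$. For every $v$,
\[
 |\mathcal L_{x_2}v|\le\|v\|_{L^1(\gamma)},\qquad|\mathcal L_{x_3}\Pi_Iv|\le C\omega^{1/(2q)}\|v\|_q\quad(2\le q\le6).
\]
The second inequality holds because the kernel of $\Pi_I$ has $L^{q'}$ norm at most $C|I|^{1/q}$.

For each of the three functionals, take an extremal $v_\psi$. Its real or imaginary part retains at least half the value. Add the three real functions so obtained, with independent coefficients uniform in $[0,1]$. Each functional then retains a further tenth with probability at least $\frac45$, so one choice works for all three. The sum has $L^2$ norm at most $k^C$, and at least $k^{-C}$ by the case $q=2$. Normalize it.
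\end{proof}

\section{From quasimodes to eigenfunctions}\label{sec:exact}
The next result is independent of the preceding construction. In it, negligible means $O(\lambda^{-\infty})$.

\begin{proposition}\label{prop:exact}
Let $(M,g)$ be a family of closed surfaces depending on $\lambda$, with uniformly bounded geometry and $\Area(M)\le\lambda$. Let $v\in H^2(M)$ be real, with $\|v\|_2=1$ and $(\Delta_g+\lambda^2)v\approx0$. For large $\lambda$ there are smooth real functions $W,u$ such that
\[
 (\Delta_g+\lambda^2+W)u=0,\qquad\|u-v\|_2+\|u-v\|_\infty\le\lambda^{-1},
\]
and $\|W\|_{C^m}$ is negligible for every $m$.
\end{proposition}
\begin{proof}
We would like to divide the error by $v$, but $v$ may be small where the error is not. Adding noise makes the error small relative to the function at most points. We then divide approximately, and iterate.

Let $\eta>0$ be a negligible bound for $\|(\Delta_g+\lambda^2)v\|_2$. Put
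\[
 \eta_j=2^{-j}\eta,\qquad\delta_j=\lambda^{-10}(j+1)^{-2},\qquad\tau_j=\lambda^{-7}\delta_j.
\]
Starting with $v_0=v$ and $W_0=0$, we construct real $v_j,W_j$ such that $\|W_j\|_\infty\le1$ and
\[
 \|P_jv_j\|_2\le\eta_j,\qquad P_j=\Delta_g+\lambda^2+W_j.
\]
Let $e_1,\dots,e_n$ be a real orthonormal eigenbasis for the eigenvalues $\mu_l$ of $P_j$ with $|\mu_l|\le\eta_j/\delta_j$. Note that $\eta_j/\delta_j\le1$ for all $j$. By min--max and bounded geometry, $n\le C\lambda^2\Area(M)\le C\lambda^3$. The projection $\sum a_le_l$ of $v_j$ differs from $v_j$ by at most $\delta_j$ in $L^2$.

With independent standard real Gaussian variables $\mathbf g=(\mathbf g_1,\dots,\mathbf g_n)$, set
\[
 v_{j+1}=\sum_l(a_l+\delta_j\mathbf g_l)e_l,\qquad r=P_jv_{j+1},\qquad\rho=\Big(\sum_le_l^2\Big)^{1/2}.
\]
With probability at least $\frac34$, we have $1+|\mathbf g|\le\lambda^2$. In that event,
\begin{equation}\label{eq:noise}
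 \|v_{j+1}-v_j\|_2\le\lambda^2\delta_j,\qquad\|r\|_2\le\lambda^2\eta_j,\qquad|r|\le\lambda^2\eta_j\rho.
\end{equation}
Where $\rho>0$, the value of $v_{j+1}$ is Gaussian with standard deviation $\delta_j\rho$. Bounding its density by the maximum gives
\[
 \mathbb E\int_M\frac{\rho^2\tau_j^4}{(v_{j+1}^2+\tau_j^2)^2}\le\frac{\tau_j}{\delta_j}\int_M\rho\le C\lambda^{-5}.
\]
Fix $\mathbf g$ for which~\eqref{eq:noise} holds and the integral is at most four times this bound. Define
\[
 W_{j+1}=W_j-\frac{r\,v_{j+1}}{v_{j+1}^2+\tau_j^2}.
\]
Then $P_{j+1}v_{j+1}=r\tau_j^2/(v_{j+1}^2+\tau_j^2)$, and hence
\[
 \|P_{j+1}v_{j+1}\|_2^2\le C\lambda^{-1}\eta_j^2\le\eta_{j+1}^2.
\]
Sobolev embedding gives $\|r\|_\infty\le C\lambda^4\eta_j$. Thus $\|W_{j+1}-W_j\|_\infty\le C\lambda^4\eta_j/\tau_j$. These bounds have negligible sum, so the induction continues.

Put $B_m=\sum_j\|W_{j+1}-W_j\|_{C^m}$, and suppose that $B_m$ is finite. Elliptic regularity for $\Delta_ge_l=(\mu_l-\lambda^2-W_j)e_l$ gives $\|e_l\|_{C^{m+1}}\le C_m(\lambda+B_m)^{C_m}$. Differentiating the formula for $W_{j+1}$, we obtain
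\[
 B_{m+1}\le C_m\sum_j\eta_j\Big(\frac{\lambda+B_m}{\tau_j}\Big)^{C_m}\le C_m'\,\eta\,(\lambda+B_m)^{C_m'}.
\]
By induction every $B_m$ is finite and negligible. Hence $W_j$ converges smoothly to a function $W$.

By~\eqref{eq:noise}, $v_j$ converges in $L^2$ to some $u$ with $\|u-v\|_2\le2\lambda^{-8}$. The limit solves $(\Delta_g+\lambda^2+W)u=0$, so it is smooth. Finally, $\|\Delta_g(u-v)\|_2\le C\lambda^{-6}$, and Sobolev embedding gives the bound in $L^\infty$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:closed} and~\ref{thm:complete}}\label{sec:proofs}
\subsection{Replacing the edge of the lens by handles}\label{subsec:handles}
Dilate the torus and its coordinates by a factor $R\in[k^4,2k^4]$. We keep the notation $g_0,g_{\rm e},S$ for the dilated objects, and measure distances with $g_{\rm e}$. The quasimodes now vanish within distance $k/4$ of $S$. The first bound in~\eqref{eq:g0} still holds, and $K_{g_0}\le-k^{-C}$ off $S$.

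Cover $S$ by a segment $S'$ of the same line, longer by at most one, which is divided into steps of length $\frac14$ by an even number of points $z_1,\dots,z_{2m}$. Let $\chi$ be a cutoff with uniformly bounded derivatives, equal to zero within distance $\frac12$ of $S'$ and to one beyond distance $\frac34$. The metric
\[
 g_1=g_{\rm e}+\chi\,(g_0-g_{\rm e})
\]
is smooth on the torus, and $\|g_1-g_{\rm e}\|_{C^2}=o(1)$.

Put $p(r)=\exp(-r/(1-r))$ for $0\le r<1$ and $p(r)=0$ for $r\ge1$. Define
\[
 \varphi_j(z)=\frac12\int_{|z-z_j|}^\infty p(r)\frac{dr}r,\qquad\varphi=\sum_j\varphi_j.
\]
At distance $r\in(0,1)$ from $z_j$,
\[
 \Delta_{g_{\rm e}}\varphi_j=\frac{p(r)}{2r(1-r)^2}.
\]
For $r\ge\frac12$, the first and second derivatives of $\varphi_j$ are bounded by $C\Delta_{g_{\rm e}}\varphi_j$. For $r\le\frac12$, we have $g_1=g_{\rm e}$. Thus $\Delta_{g_1}\varphi_j\ge\frac12\Delta_{g_{\rm e}}\varphi_j\ge0$ away from $z_j$.

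The metric $e^{2\varphi}g_1$ has curvature $e^{-2\varphi}(K_{g_1}-\Delta_{g_1}\varphi)$. Let $r$ now be the distance to the nearest $z_j$. Within distance $\frac34$ of $S'$, we have $r\le\frac78$, $e^{-2\varphi}\asymp r$ and $\Delta_{g_1}\varphi\ge c/r$. The curvature there is at most $-c$. Elsewhere $g_1=g_0$ and $\varphi$ is bounded, so the curvature is at most $-k^{-C}$.

Take two copies of the torus, cut both along the slits $[z_{2j-1},z_{2j}]$, and glue them crosswise. The result is a closed connected surface, on which $\upsilon=\sqrt{z-z_j}$ is a complex coordinate at each branch point. There
\[
 \varphi=-\tfrac12\log|z-z_j|+\varphi_*,
\]
where $\varphi_*$ is a smooth function of $z$ and $|z-z_j|=|\upsilon|^2$. The lifted metric is therefore $4e^{2\varphi_*}|d\upsilon|^2$, which is smooth and nondegenerate.

Every point now has a coordinate disk of fixed size in which the metric, its inverse and all their derivatives are bounded uniformly in $k$. In negative curvature no geodesic loop is contractible, so the injectivity radius is bounded below. After a further dilation by an absolute constant $R_0$, we obtain a closed surface $(M,g')$ with
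\begin{equation}\label{eq:gprime}
 -\tfrac12\le K_{g'}\le-k^{-C},\qquad\inj(M)\ge2,\qquad|\nabla^jK_{g'}|\le C_j,\qquad\Area(M)\le k^C.
\end{equation}
We place the functions of Proposition~\ref{prop:torus} and Lemma~\ref{lem:large} on one copy of the torus and extend them by zero. They are quasimodes with negligible error at the frequency
\[
 \lambda=\frac\omega{R_0R}=\frac{2\pi N}{\epsilon R_0R}.
\]
After normalization, \eqref{eq:large} holds with $\lambda$ in place of $\omega$ and with a subsegment $\gamma$ of length one.

Every large $\lambda$ arises in this way. Indeed, $N$ grows by a factor at most $k^{15}$ when $k$ increases by one, while~\eqref{eq:epsilon} lets $\omega$ vary by a factor $k^{16}$. The second condition in~\eqref{eq:epsilon} restricts $\omega^2$ to an arithmetic progression of step $2\pi/(hL)=o(\omega^2)$. The free choice of $R$ fills the gaps.

\subsection{Proof of Theorem~\ref{thm:closed}}
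Apply Proposition~\ref{prop:exact} to $(M,g')$ and to the function $v$ of Lemma~\ref{lem:large}. Put $g=(1+\lambda^{-2}W)g'$. In dimension two, $\Delta_g=(1+\lambda^{-2}W)^{-1}\Delta_{g'}$. Hence $-\Delta_gu=\lambda^2u$. Since $W$ is negligible with all its derivatives, \eqref{eq:gprime} gives~\eqref{eq:geometry}. Also $\|u\|_2=1+o(1)$.

The function $u$ inherits~\eqref{eq:large} from $v$. This proves the first bound in~\eqref{eq:lower} for $q\le6$. By~\eqref{eq:unit} with $q=\infty$, and the interior gradient estimate at the scale $\lambda^{-1}$,
\begin{equation}\label{eq:gradient}
 \|\nabla u\|_\infty\le C\big(\lambda\|u\|_\infty+\lambda^{-1}\|\Delta_gu\|_\infty\big)\le C\lambda^{3/2}.
\end{equation}
The $g'$-geodesic $\gamma$ is negligibly close to a $g$-geodesic segment of length one. On that segment, \eqref{eq:large} and~\eqref{eq:gradient} give $\|u\|_{L^q}\ge\|u\|_{L^1}\ge k^{-C}\lambda^{1/4}$. This is the second bound for $q\le4$.

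By~\eqref{eq:gradient} again, $|u|\ge k^{-C}\lambda^{1/2}$ on a disk of radius $k^{-C}\lambda^{-1}$. Integrating over this disk, and over a diameter of it, gives the lower bounds $k^{-C}\lambda^{1/2-2/q}$ and $k^{-C}\lambda^{1/2-1/q}$. Since $k\le\log\lambda$, this completes the proof of~\eqref{eq:lower}.

Finally, the functions $v_\psi$ form a space of dimension at least $N/(16k)\ge\lambda k^{-C}$. On this space $\Delta_{g'}+\lambda^2$ has negligible norm, and therefore so does $\Delta_g+\lambda^2$. The spectral theorem gives the stated number of eigenvalues.\qed

\subsection{Proof of Theorem~\ref{thm:complete}}
Enumerate the rational numbers above $\lambda_0$ as $\lambda^{(j)}$, $j\in\Z$. For each $j$, let $\T_j^+$ and $\T_j^-$ be the two slit tori of Section~\ref{subsec:handles} at the frequency $\lambda^{(j)}$, with the metric $g'$.

Near the first slit $[z_1,z_2]$, this metric is $R_0^2e^{2\varphi}g_{\rm e}$ and does not depend on $j$. Glue $\T_j^+$ crosswise to $\T_{j+1}^-$ along the first slit, and to $\T_j^-$ along all the other slits. The resulting surface is connected and has the same local models as before. It is therefore complete, with negative curvature and bounded geometry.

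Given $A$ and a large $\lambda$, choose $\lambda^{(j)}$ in the middle third of $I=[\lambda,\lambda+\lambda^{-A}]$. Let $v$ be the function of Lemma~\ref{lem:large}, supported in $\T_j^+$, and put $u=\1_I(P)v$. By the spectral theorem, $v-u$ and $\Delta(v-u)$ are negligible in $L^2$. Hence $v-u$ is negligible in $L^\infty$, and $u$ satisfies~\eqref{eq:large}.

Estimate~\eqref{eq:gradient} holds for $u$, by applying~\eqref{eq:unit} to $u$ and to $\Delta u$. The argument in the proof of Theorem~\ref{thm:closed} now gives~\eqref{eq:lower} for $u$. Since $\|v\|_2=1$, both operator norms have the asserted lower bounds.\qed

\end{document}
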